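# Configuration spaces and exotic families of 4-manifolds with infinite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed oriented smooth 4-manifold of signature zero whose fundamental group is not virtually free. We prove that $X$ is the fibre of a smooth bundle over $S^6$ that is topologically trivial and has infinite order in $\pi_6\mathrm{BDiff}(X)$. Nothing is assumed about $\pi_2(X)$ or the smooth structure. In particular, the generalized Smale conjecture fails for all these manifolds. The same bundles exist, with no condition on the signature, when $X$ is the interior of a compact manifold with nonempty boundary. We construct them by sweeping Watanabe's loop of diffeomorphisms of $D^4$ over the fundamental class of $X$. They are detected by an invariant of germs of homeomorphisms, defined using configurations of three points. This invariant is nonzero on Watanabe's class, and it vanishes on every spherical family of homeomorphisms of a 4-manifold whose fundamental group has a one-ended subgroup.

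## 1. Introduction

A smooth bundle is *exotic* if it is trivial as a topological bundle but not as a smooth one. Exotic $X$-bundles over $S^{k+1}$ come from the kernel of

$$i_*:\pi_k\mathrm{Diff}(X)\to\pi_k\mathrm{Homeo}(X).$$

This kernel vanishes in dimensions at most three. In dimension four there is the following basic problem.

**Question 1.1.** Which smooth 4-manifolds are fibres of exotic bundles over spheres?

Gauge theory has produced many examples, beginning with Ruberman [Ru]. Auckly and Ruberman [AR] built manifolds, with prescribed fundamental group, for which the kernel has infinite rank. Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM] found exotic diffeomorphisms of certain closed aspherical manifolds. Kang, Park and Taniguchi [KPT] found them on all $\mathbb F_2$-homology spheres and all homotopy $K3$ surfaces. By a different method, Watanabe [Wa1, Wa2] showed that configuration space integrals detect exotic $D^4$-bundles. In each of these results the fibre is either constructed for the purpose or has very restricted homology.

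Lin and Xie [LX] began the study of an arbitrary fibre. They proved that Watanabe's integrals depend only on a formal smooth structure. They deduced that the space of smooth structures on any compact orientable 4-manifold has nonzero rational $\pi_2$ [LX, Theorem 1.11]. This does not answer Question 1.1, because a nontrivial family of smooth structures may come from a family of homeomorphisms, and then the smooth bundle is trivial. They conjectured that Watanabe's bundles stay exotic when placed in a fixed ball of any oriented 4-manifold [LX, Conjecture 1.13]. They also pointed out that the intersection form obstructs the definition of the integrals on a general fibre [LX, Remark 1.14].

Our main result gives a positive answer to Question 1.1 under hypotheses on the fundamental group and the signature alone. Virtually free groups are understood to include the finite groups.

**Theorem 1.2.** *Let $\bar X$ be a compact connected oriented smooth 4-manifold with interior $X$. Suppose that $\pi_1(X)$ is not virtually free, and that $\bar X$ has nonempty boundary or vanishing signature. Then the kernel of*

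$$i_*:\pi_5\mathrm{Diff}(X)\to\pi_5\mathrm{Homeo}(X)$$

*contains an element of infinite order. Hence $X$ is the fibre of an exotic bundle over $S^6$.*

The theorem covers, for example, every smooth structure on $T^4$, $S^2\times T^2$ or a hyperbolic 4-manifold. It also covers the connected sum of any of these with an arbitrary closed oriented manifold of signature zero. As far as we know, no earlier result gives exotic bundles without restricting $\pi_2$ or the smooth structure.

**Corollary 1.3.** *Let $X$ be a closed manifold as in Theorem 1.2. For no compact Lie subgroup $\Gamma\subset\mathrm{Diff}(X)$ is $\pi_5(\Gamma)\otimes\mathbb Q\to\pi_5\mathrm{Diff}(X)\otimes\mathbb Q$ surjective. In particular, $\mathrm{Isom}(X,g)\to\mathrm{Diff}(X)$ is not a weak homotopy equivalence for any Riemannian metric $g$.*

The proof rests on a new obstruction. Let $\mathcal E$ be the space of topological embeddings $D^4\to\mathbb R^4$, and let $\mathcal E^{sm}$ be the space of smooth ones. By Kister's theorem [Ki], this pair is a model for $(\mathrm{Top}(4),O(4))$. For $n\ge5$ we define a homomorphism $\Psi$ from $\pi_n(\mathcal E,\mathcal E^{sm})$ to a rational vector space. Taking the germ at a point then gives a homomorphism $\Psi_X$ on $\pi_n(\mathrm{Homeo}(X),\mathrm{Diff}(X))$.

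**Theorem 1.4.**

1. *Let $f$ be a loop in $\mathrm{Diff}_\partial(D^4)$ whose configuration space integral for the tetrahedron is nonzero. Then $\Psi$ is nonzero on the scanning class $\mathrm{sc}(f)\in\pi_6(\mathcal E,\mathcal E^{sm})$.*
2. *Let $X$ be a connected oriented smooth 4-manifold without boundary, not necessarily compact. Suppose that $\pi_1(X)$ contains a finitely generated one-ended subgroup. Then $\Psi_X$ vanishes on the image of $\pi_n\mathrm{Homeo}(X)$ for all $n\geq5$.*

Part (2) needs some hypothesis. It fails for $S^4$, by part (1) and the inclusion $\mathrm{Top}(4)\subset\mathrm{Homeo}(S^4)$.

**Remark 1.5.** Question 1.1 is not settled in full. We do not treat virtually free groups. For a closed manifold $X$ of nonzero signature, we obtain the conclusion only for $X\setminus\{\mathrm{pt}\}$ and for connected sums $X\#Y$ of signature zero. The signature enters only in the construction of the bundle. Our bundles are not those of [LX, Conjecture 1.13], and we make no claim about that conjecture.

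**Remark 1.6.** The idea of passing to the topological derivative is taken from [LX]. The invariant $\Psi$ is modelled on the element of a free Lie algebra that Ihara [Ih] and Drinfeld [Dr] attach to an automorphism of the configuration spaces of the plane. Theorem 1.4(1) is a geometric counterpart of Willwacher's correspondence between the tetrahedron and the first Grothendieck–Teichmüller element [Wi]. Collinear triples and scanning by arcs appear in [BCSS] and [BG]. The relations in Lemma 6.2 are analogues of Bezrukavnikov's relations for surfaces [Be].

### Organization of the paper

Section 2 outlines the proof and Section 3 collects the background. Section 4 defines $\Psi$. The two parts of Theorem 1.4 are proved in Sections 5 and 6. Section 7 constructs the bundles and proves Theorem 1.2 and Corollary 1.3.

## 2. Sketch of the argument

Place a small copy of Watanabe's loop at a point of $X$, and let that point run over the fundamental class. This gives a 5-dimensional family of diffeomorphisms, which is topologically trivial by the Alexander trick. The germ of the trivialization at a point is a multiple of $\mathrm{sc}(f)$. If the family were also smoothly trivial, we would obtain a 6-sphere of homeomorphisms of $X$ with this germ. Theorem 1.4 rules that out.

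To define $\Psi$, apply a family of germs to the path of collinear triples that runs from $((12)3)$ to $(1(23))$. This gives a homotopy class $\psi$ in the configuration space of three points. In the tetrahedron integral, the product of two propagators is Poincaré dual to the set of collinear triples. That observation proves Theorem 1.4(1).

For Theorem 1.4(2), lift the homeomorphisms to the universal cover and send the two outer points to infinity along the one-ended subgroup $H$. This expresses $\psi$ through a class $v$ in the configuration space of two points. Since $H$ has one end, $v$ is $H$-invariant up to a correction term, and the correction can be removed. An invariant class can involve only spheres that pair trivially with all the others in play. Such spheres cannot produce $\psi$. No propagator on $X$ is needed.

## 3. Preliminaries

### 3.1. Conventions

Spaces of smooth maps carry the weak $C^\infty$ topology, and spaces of continuous maps carry the compact-open topology. Relative groups such as $\pi_n(\mathrm{Homeo},\mathrm{Diff})$ are those of the inclusion map. We write $\pi_n^{\mathbb Q}=\pi_n\otimes\mathbb Q$.

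The ordered configuration space of $k$ points in $Y$ is $C_k(Y)$. It is simply connected when $Y$ is a simply connected 4-manifold. For a simply connected space, $\pi^{\mathbb Q}_{*+1}$ is a graded Lie algebra under the Whitehead product. We write $L(-)$ for a free graded Lie algebra.

**Lemma 3.1.** *Let $Y$ be a simply connected noncompact 4-manifold. Then $\pi^{\mathbb Q}_{*+1}(Y)$ is freely generated by $\pi_2^{\mathbb Q}(Y)$ and any subspace of $\pi_3^{\mathbb Q}(Y)$ that maps isomorphically onto $H_3(Y;\mathbb Q)$.*

*Proof.* The Hurewicz map is bijective in degree 2 and onto in degree 3, and $H_i(Y)=0$ for $i\ge4$. So bases of the two subspaces define a rational equivalence from a wedge of spheres to $Y$. ∎

### 3.2. Anchored paths

Fix $n\ge5$ and a simply connected space $C$. An *anchor* is a subspace that is contractible or homotopy equivalent to a product of 3-spheres. Its homotopy groups are finite above degree 3. For anchors $A$ and $A'$, the fibration $\Omega C\to\mathrm{Path}(C;A,A')\to A\times A'$ therefore gives

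$$\pi_n^{\mathbb Q}\mathrm{Path}(C;A,A')\cong\pi_{n+1}^{\mathbb Q}(C).\tag{3.1}$$

Now let $C=C_k(Y)$, and let $(\phi_b)_{b\in S^n}$ be a based family of homeomorphisms of $Y$. A configuration $p$ is *anchored by* $A$ if $\phi_b(p)\in A$ for all $b$. If $p$ and $q$ are anchored, apply the family to a path from $p$ to $q$. By (3.1) this defines a class

$$[p,q]\in\pi_{n+1}^{\mathbb Q}(C).$$

The following properties are immediate.

- The class does not depend on the path, and it is additive in $\phi$.
- We have $[p,q]+[q,r]=[p,r]$.
- The class does not change if an anchor is enlarged, or if $p$ moves through configurations with the same anchor.
- If the anchors and the family of paths lie in a simply connected subspace, then the class comes from that subspace.

### 3.3. One-ended groups

Let $H$ be a finitely generated group with one end. Modules are over $\mathbb QH$. Tensor products are over $\mathbb Q$, with the diagonal action.

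**Lemma 3.2.** *Let $A$ be any module.*

1. *If every finite subset of a module $W$ lies in a projective submodule, then $H^0(H;W\otimes A)=H^1(H;W\otimes A)=0$.*
2. *If $\bar V$ embeds in a free module, then $H^0(H;\bar V\otimes A)=0$, and $H^1(H;\bar V^{\otimes m})=0$ for $m\ge2$.*

*Proof.* Since $H$ has one end, $H^0(H;\mathbb QH)=H^1(H;\mathbb QH)=0$. A 1-cocycle is determined by its values on finitely many generators. So $H^0$ and $H^1$ vanish on every module whose finite subsets lie in projective submodules. The tensor product of a projective module with any module is projective. This proves (1) and the first claim of (2).

If $\bar V\subset F$ with $F$ free, the second claim follows from the exact sequence

$$H^0(H;(F/\bar V)\otimes\bar V^{\otimes m-1})\to H^1(H;\bar V^{\otimes m})\to H^1(H;F\otimes\bar V^{\otimes m-1}),$$

whose outer terms vanish. ∎

### 3.4. The tetrahedron integral

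Let $G=\mathrm{Diff}_\partial(D^4)$, viewed as a group of diffeomorphisms of $\mathbb R^4$. A loop $f$ in $G$ clutches an $\mathbb R^4$-bundle $E_f\to S^2$. Write $\bar C_k$ for the Fulton–MacPherson compactification of $C_k(\mathbb R^4)$, including its faces at infinity, and $\bar C_k(E_f)$ for the fibrewise version.

Suppose that $E_f$ is framed, in the standard way outside $D^4$. Suppose also that $P:\bar C_2(E_f)\to S^3$ is smooth and restricts, on the boundary, to the direction map given by the framing. Choose antipodally invariant 3-forms $\alpha_1,\dots,\alpha_6$ on $S^3$, each of integral 1. Put

$$I(f)=\frac1{6!}\sum_\sigma\int_{\bar C_4(E_f)}\ \bigwedge_{1\le i<j\le4}P_{ij}^*\alpha_{\sigma(ij)},\tag{3.2}$$

where $\sigma$ runs over the bijections from the six pairs to $\{1,\dots,6\}$.

**Theorem 3.3** (Watanabe). *The number $I(f)$ is independent of the choices, and it defines a nonzero homomorphism $\pi_1^{\mathbb Q}(G)\to\mathbb R$.*

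This is the case $d=4$, $k=2$ of [Wa2, Theorem 1.1], where the graph homology is spanned by the tetrahedron. The freedom to use six different forms is [LX, Lemma 7.1].

## 4. An invariant of germs

Let $P^0(x,y)=(y-x)/|y-x|$. Let $T=(S^3)^3$, with coordinates $(u_{12},u_{23},u_{13})$. If $P$ is an $S^3$-valued function of pairs, we also write $P$ for the $T$-valued function $(P_{12},P_{23},P_{13})$ of triples. Put

$$N_-=\{u_{23}\ne-u_{13}\},\qquad N_+=\{u_{12}\ne-u_{13}\},\qquad N=N_-\cup N_+ .$$

Then $N_\pm\simeq S^3\times S^3$ and $N_-\cap N_+\simeq S^3$. The space $N$ is simply connected, since its complement in $T$ has codimension 6.

Let $\Pi\subset T$ be the closed set of triples that satisfy $s_1u_{12}+s_2u_{23}=s_3u_{13}$ for some $s_i\ge0$, not all zero. Then $P^0(C_3(\mathbb R^4))\subset\Pi\subset N$. Moreover,

$$|x_1-x_2|<|x_3-x_2|\ \Rightarrow\ P^0(x_1,x_2,x_3)\in N_-,\tag{4.1}$$

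and the opposite inequality implies $P^0(x_1,x_2,x_3)\in N_+$.

Let $\mathcal P=\mathrm{Path}(N;N_-,N_+)$. Let $\mathcal P_0\subset\mathcal P$ consist of the paths whose first half lies in $N_-$ and whose second half lies in $N_+$. Evaluation at the midpoint gives $\mathcal P_0\simeq S^3$. So for $n\ge5$,

$$\pi_n^{\mathbb Q}(\mathcal P,\mathcal P_0)\cong\pi_n^{\mathbb Q}(\mathcal P)\cong\pi_{n+1}^{\mathbb Q}(N).\tag{4.2}$$

Fix a unit vector $\mathbf e$. For $x\in\mathbb R^4$, $\rho>0$ and $0<\tau<1$, put

$$\ell(x,\rho,\tau)=\bigl(x-\tau\rho\mathbf e,\ x,\ x+(1-\tau)\rho\mathbf e\bigr).$$

This parametrizes the closed submanifold $\Lambda=\{P^0_{12}=P^0_{23}=\mathbf e\}$ of $C_3(\mathbb R^4)$.

**Definition 4.1.** Let $\phi:(D^n,\partial D^n)\to(\mathcal E,\mathcal E^{sm})$ be based at the inclusion. Consider the paths

$$\tau\mapsto P^0\phi_b\,\ell(0,\rho,\tau),\qquad\tau\in[\delta,1-\delta].$$

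Choose $\rho$ so small that they lie in $N_-\cap N_+$ for $b\in\partial D^n$. This is possible because those $\phi_b$ are smooth. Then choose $\delta$ so small that, for every $b$, the path runs from $N_-$ to $N_+$. This is possible by (4.1). We obtain a map $(D^n,\partial D^n)\to(\mathcal P,\mathcal P_0)$, and $\Psi(\phi)\in\pi_{n+1}^{\mathbb Q}(N)$ is its class under (4.2).

Decreasing $\rho$ or $\delta$ changes this map by a homotopy. The same choices can be made for any compact family, so $\Psi$ is a well-defined homomorphism on $\pi_n(\mathcal E,\mathcal E^{sm})$.

Let $X$ be a smooth 4-manifold without boundary. Fix a chart $B\subset X$, identified with a round ball about $0$ that contains $D^4$. The topological and the smooth embeddings $D^4\to X$ both fibre over $X$, by evaluation at $0$. Shrinking the disc identifies the fibres with the corresponding fibres for $B$, and likewise for $\mathbb R^4$. Hence the relative homotopy groups of the pair of embedding spaces are the same for $X$, $B$ and $\mathbb R^4$. Restriction to $D^4$ therefore defines

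$$\Psi_X:\pi_n(\mathrm{Homeo}(X),\mathrm{Diff}(X))\to\pi_n(\mathcal E,\mathcal E^{sm})\xrightarrow{\ \Psi\ }\pi_{n+1}^{\mathbb Q}(N).$$

Finally, let $(f_s)_{s\in[0,1]}$ be a based loop in $G$. For $b=(s,r)\in\square=[0,1]^2$, let $F_b(y)=rf_s(y/r)$ be its Alexander isotopy, with $F_{(s,0)}=\mathrm{id}$. We call $\{r=1\}$ the *top side* of $\square$. On the other three sides $F_b=\mathrm{id}$. The *scanning class* $\mathrm{sc}(f)\in\pi_6(\mathcal E,\mathcal E^{sm})$ is represented by

$$\square\times\{|x|\le2\}\to\mathcal E,\qquad(b,x)\mapsto\bigl(y\mapsto F_b(x+y)-x\bigr).$$

It depends only on the homotopy class of $f$, and it is additive in $f$.

## 5. Comparison with the configuration space integral

In this section we prove Theorem 1.4(1). We may replace $f$ by a nonzero multiple.

### 5.1. A propagator

Let $\mathcal Q$ be the space of pairs $(A,P)$ of the following kind. The map $A:\mathbb R^4\to GL_4(\mathbb R)$ equals the identity outside $D^4$. The map $P:\bar C_2\to S^3$ satisfies $P(y,x)=-P(x,y)$ and equals $P^0$ on the faces at infinity. On the diagonal face it sends a direction $w$ at $x$ to $A(x)w/|A(x)w|$.

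The group $\pi_1(\mathcal Q)$ is finite. Indeed, $\mathcal Q$ fibres over $\Omega^4GL_4(\mathbb R)$, whose fundamental group $\pi_5SO(4)$ is finite. The fibre is a space of sections, relative to the boundary, of an $S^3$-bundle over the 8-manifold $\bar C_2/\mathbb Z_2\simeq\mathbb{RP}^3$. Its fundamental group is built from subquotients of the groups

$$H^j(\bar C_2/\mathbb Z_2,\partial;\pi_{j+1}S^3).$$

These vanish for $j=2$ by Poincaré duality, and they are finite for all other $j$.

After passing to a multiple of $f$, the loop $(df_s,\,P^0\circ(f_s\times f_s))$ is therefore null-homotopic in $\mathcal Q$. Choose a smooth null-homotopy $(A_b,P_b)_{b\in\square}$. It equals this loop on the top side and equals $(1,P^0)$ on the other sides. Together with the standard data over the second hemisphere of $S^2$, it gives a framing of $E_f$ and a map $P$ as in Section 3.4. The second hemisphere contributes nothing to (3.2), because there the integrand is pulled back from the fibre.

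Put $\mathcal W=\square\times\bar C_3$, a manifold of dimension 14, and consider $P:\mathcal W\to T$. Then

$$P(\partial\mathcal W)\subset\Pi.\tag{5.1}$$

To see this, take first a face where exactly two points collide, or where exactly one point goes to infinity. There one of the relations $u_{13}=u_{23}$, $u_{12}=u_{13}$, $u_{12}=-u_{23}$ holds. On every other face, and over $\partial\square$, the value of $P$ is a limit of values of $P^0$.

### 5.2. Localization to collinear triples

Regard $S^3$ as the unit quaternions, and put $\eta_1=u_{13}^{-1}u_{12}$ and $\eta_2=u_{13}^{-1}u_{23}$. Then $T\setminus N=\{\eta_1=\eta_2=-1\}$. Let $O$ be a closed ball about $-1$, so small that

$$N'=T\setminus\{\eta_1\in O,\ \eta_2\in O\}$$

contains $\Pi$. The inclusion $N'\subset N$ is a homotopy equivalence.

Choose a 3-form $\nu$ of integral 1 supported in $O$, and put $\nu_i=\eta_i^*\nu$. If $\omega_{ij}\in H^3(T)$ are the standard generators, then

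$$[\nu_1]=\omega_{12}-\omega_{13},\qquad[\nu_2]=\omega_{23}-\omega_{13}.$$

The interior of $\mathcal W$ is homotopy equivalent to $C_3(\mathbb R^4)$, whose homology lies in degrees 0, 3 and 6. So the interior has $H^5=0$ and $H^6_c\cong H_8=0$. By (5.1), there is a 5-form $Y$ with compact support in the interior and $dY=P^*(\nu_1\wedge\nu_2)$.

**Lemma 5.1.** $\displaystyle I(f)=\pm\int_{\square\times\Lambda}P^*\nu_1\wedge Y$.

*Proof.* Choose each $\alpha_i$ supported near a pair of antipodal points, with any three of the six axes linearly independent. Fix one term of (3.2). The three edges among the vertices $1,2,3$ contribute $P^*\mu$, where $\mu$ is a top form on $T$ of integral 1. The support of $\mu$ misses $\Pi$, so $P^*\mu$ has compact support in the interior of $\mathcal W$.

Integrate the other three forms over the position of $x_4$. This gives a 5-form $Y'$ on the interior of $\mathcal W$. We compute $dY'$ by Stokes' theorem along the fibre. The sphere at infinity contributes nothing, because the three maps $P_{i4}$ agree there. The spheres about $x_1,x_2,x_3$ together contribute the pullback by $P$ of a closed form in the class

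$$\pm(\omega_{12}\omega_{13}-\omega_{12}\omega_{23}+\omega_{13}\omega_{23})=\mp[\nu_1\wedge\nu_2].$$

Since $H^5=0$, it follows that $\mp Y'=Y+P^*y+d\beta$, for a form $y$ on $T$ and a form $\beta$ on the interior. We have $\mu\wedge y=0$ for dimension reasons, and $d\beta$ contributes nothing by Stokes' theorem. So our term equals $\pm\int_{\mathcal W}P^*\mu\wedge Y$, with a sign that does not depend on the term.

This last integral depends only on $\int_T\mu$. Indeed, for an 8-form $\zeta$ on $T$,

$$\int P^*d\zeta\wedge Y=\pm\int P^*(\zeta\wedge\nu_1\wedge\nu_2)=0.$$

So all the terms of (3.2) are equal, and we may take $\mu$ to be $\pm\,\omega_{12}\omega_{23}\wedge\nu_1$, using any representatives of the $\omega_{ij}$.

The form $P^*\nu_1\wedge Y$ has compact support, and it is closed because $\nu_1\wedge\nu_1=0$. The class $P^*(\omega_{12}\omega_{23})$ equals $(P^0)^*(\omega_{12}\omega_{23})$, since $\square$ is contractible. This class is Poincaré dual to $\square\times\Lambda$, and the lemma follows. ∎

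### 5.3. Proof of Theorem 1.4(1)

Consider a box

$$\mathcal B=\square\times\{|x|\le r_1\}\times[\varepsilon,r_2]\ \ni(b,x,\rho).$$

We choose $r_2$ large, then $r_1$ large, then $\varepsilon$ small, and finally $\delta$ small. Define two families of paths in $T$, with $\tau\in[\delta,1-\delta]$:

$$\Theta(b,x,\rho)(\tau)=P_b\,\ell(x,\rho,\tau),\qquad\Theta'(b,x,\rho)(\tau)=P^0F_b\,\ell(x,\rho,\tau).$$

All these paths run from $N_-$ to $N_+$, because two of the three points nearly collide at each end. The family $\Theta'$ takes values in $\mathcal P$. On the top side of $\square$ we have $\Theta=\Theta'$. The other faces of $\mathcal B$ behave as follows.

- Over the other three sides of $\square$, both families are constant at $(\mathbf e,\mathbf e,\mathbf e)$.
- For $|x|=r_1$, all three points are far from the origin, and both families stay near $(\mathbf e,\mathbf e,\mathbf e)$.
- For $\rho=r_2$ and $\tau\le1/2$, the point $x_3$ is far from $x_1$ and $x_2$, so $u_{13}$ and $u_{23}$ are near $\mathbf e$. For $\tau\ge1/2$ the same holds for $u_{12}$ and $u_{13}$. So both families lie in $\mathcal P_0$.
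- For $\rho=\varepsilon$, the three coordinates of $\Theta$ are near the direction of $A_b(x)\mathbf e$, so $\Theta$ lies in $\mathcal P_0$. The restriction of $\Theta'$ to this face represents $\Psi(\mathrm{sc}f)$.

Thus $\Theta|_{\partial\mathcal B}$ is a 6-sphere in $\mathcal P$. In $\pi_6(\mathcal P,\mathcal P_0)$, its class equals that of the top face. Now apply the homotopy addition theorem to $\Theta':\mathcal B\to\mathcal P$. It shows that the class of the top face equals, up to sign, the class of the face $\rho=\varepsilon$. Hence

$$[\Theta|_{\partial\mathcal B}]=\pm\Psi(\mathrm{sc}f)\quad\text{in }\pi_6^{\mathbb Q}(\mathcal P).\tag{5.2}$$

Suppose that $\Psi(\mathrm{sc}f)=0$. The space $\mathcal P_T=\mathrm{Path}(T;N_-,N_+)$ has finite $\pi_7$. By (5.2), $\Theta$ is then a torsion element of $\pi_7(\mathcal P_T,\mathcal P)$. So its adjoint, the restriction of $P$ to the 8-disc $\mathcal B\times[\delta,1-\delta]\subset\square\times\Lambda$, is a torsion element of $\pi_8(T,N)\cong\pi_8(T,N')$. We may assume that the interior of this disc contains the support of $Y|_{\square\times\Lambda}$.

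For any smooth map $g:(D^8,\partial D^8)\to(T,N')$, choose a primitive $Y_g$ of $g^*(\nu_1\wedge\nu_2)$ with compact support in the interior. Put

$$h(g)=\int_{D^8}g^*\nu_1\wedge Y_g .$$

As for Whitehead's integral formula for the Hopf invariant, Stokes' theorem shows that $h$ is a well-defined homomorphism $\pi_8(T,N')\to\mathbb R$. It vanishes on torsion elements. By Lemma 5.1, $I(f)=0$. ∎

## 6. Families of homeomorphisms

In this section we prove Theorem 1.4(2). Let $H\subset\pi_1(X)$ be a finitely generated one-ended subgroup, and let $M$ be the universal cover of $X$. Lift the chart to a ball $B\subset M$ with centre $x$. Put

$$V=\pi_2^{\mathbb Q}(M)=H_2(M;\mathbb Q),\qquad W=H_3(M;\mathbb Q),\qquad\mathfrak g_k=\pi_{*+1}^{\mathbb Q}C_k(M).$$

Let $\lambda$ be the $\mathbb Q$-valued intersection form on $V$. The group $H$ acts on all these objects, and it acts diagonally on $C_k(M)$.

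### 6.1. The end determined by $H$

A Cayley graph of $H$ maps properly and equivariantly to $M$, with the identity going to $x$. So for each compact set $K\subset M$, exactly one component $M_K$ of $M\setminus K$ contains all but finitely many points of $Hx$. We have $M_{hK}=hM_K$ for $h\in H$.

**Lemma 6.1.** *Every finite subset of $W$ lies in a projective $\mathbb QH$-submodule.*

*Proof.* The sets $M_K$ define an $H$-fixed end $\xi$ of $M$. Let $\mathcal U$ be the space of all other ends. Since $H^1(M)=0$, the group $W\cong H^1_c(M;\mathbb Q)$ consists of the locally constant functions on the ends, modulo constants. So $W$ is the module of compactly supported locally constant functions on $\mathcal U$.

We claim that $H$ acts properly on $\mathcal U$. A compact set $A\subset\mathcal U$ contains no end of $M_K$, for some compact connected $K\ni x$. For all but finitely many $h$, we have $hK\subset M_K$ and $K\subset M_{hK}$. The connected set $M\setminus M_K$ then misses $hK$ and contains $K$, so it lies in $M_{hK}$. Thus $A$ consists of ends of $M_{hK}$, while $hA$ contains no such end. This proves the claim.

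Given finitely many compact open subsets of $\mathcal U$, each of their translates meets only finitely many other translates. So these translates cut their union into disjoint compact open sets, which $H$ permutes with finite stabilizers. The characteristic functions of these sets span a projective submodule. ∎

Let $\{1,\dots,j\}\to\{1,\dots,k\}$ be an injection. Represent a class of $\mathfrak g_j$ by configurations in a compact set $K$, and place the remaining points at fixed distinct positions in $M_K$. Since $M_K$ is connected, this defines an $H$-equivariant Lie homomorphism $\mathfrak g_j\to\mathfrak g_k$, which we call *parking*. Composites of parking maps are parking maps.

For $w\in\mathfrak g_1$, write $w_i\in\mathfrak g_k$ for its image in the $i$-th position. Let $t\in\mathfrak g_2$ be the class of one point orbiting the other, which has degree 2. Write $t_{ij}=t_{ji}\in\mathfrak g_k$ for its images.

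Parking splits the map $\mathfrak g_k\to\mathfrak g_{k-1}$ that forgets the last point. So the kernel $\mathfrak f_k$ of this map is the homotopy Lie algebra of $M$ with $k-1$ points removed. Choose a lift $\widetilde W\subset\pi_3^{\mathbb Q}(M)$ of $W$. By Lemma 3.1,

$$\mathfrak g_1=L(V\oplus\widetilde W),\qquad\mathfrak f_k=L(V_k,\widetilde W_k,t_{1k},\dots,t_{k-1,k}).\tag{6.1}$$

Let $U\subset C_2(M)$ be an invariant deleted tubular neighbourhood of the diagonal. It is equivalent to an $S^3$-bundle over $M$. So $\pi_m^{\mathbb Q}(U)\to\pi_m^{\mathbb Q}(M)$ is injective for $m=4$, and bijective for $m=2$ and $m\ge5$. For $w\in\mathfrak g_1$ of degree $n\geq5$, let $dw\in\mathfrak g_2$ be the image of its lift to $U$. Put

$$\Delta w=w_1+w_2-dw\in\mathfrak f_2 .$$

If $w$ is a Lie polynomial in elements $a\in V$, then $dw$ is the same polynomial in the elements $a_1+a_2$.

### 6.2. Relations

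**Lemma 6.2.** *For $a,a'\in V$ and distinct indices $i,j,l$,*

$$[a_i,a'_j]=\pm\lambda(a,a')\,t_{ij},\qquad[a_i+a_j,t_{ij}]=0,\qquad[a_l,t_{ij}]=0,\qquad[t_{ij},t_{il}+t_{jl}]=0.$$

*Proof.* By the relative Hurewicz theorem, $\pi_4(M^2,C_2(M))\cong\mathbb Z$. The isomorphism is the intersection number with the diagonal, and the generator has boundary $\pm t$. The product $[a_1,a_2']$ is the boundary of the top cell of $a\times a'$. This gives the first relation.

The second relation holds in $\pi_4^{\mathbb Q}(U)$, because it holds after projection to $M$. In the third relation, the two classes have representatives with disjoint supports, so they extend over a product of spheres. The fourth is the usual relation in $C_3(\mathbb R^4)$. ∎

Let $V'\subset V$ be a submodule, and let $R=\{a\in V':\lambda(a,V')=0\}$. For $k\le3$ we define:

- $\mathfrak s_k\subset\mathfrak g_k$, the subalgebra generated by all the $V'_i$ and $t_{ij}$;
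- $\mathfrak j_k\subset\mathfrak s_k$, the ideal generated by all the $R_i$;
- $\mathfrak l_k=L(V'_k,t_{1k},\dots,t_{k-1,k})\subset\mathfrak f_k$;
- $\mathfrak i_k\subset\mathfrak l_k$, the ideal generated by $R_k$.

**Lemma 6.3.** *We have $\mathfrak s_k\cap\mathfrak f_k=\mathfrak l_k$ and $\mathfrak j_k\cap\mathfrak f_k=\mathfrak i_k$. In degree $n\geq 5$, we have $\Delta(\mathfrak s_1)\subset\mathfrak l_2$ and $\Delta(\mathfrak j_1)\subset\mathfrak i_2$.*

*Proof.* Regard $\mathfrak s_{k-1}$ as a subalgebra of $\mathfrak s_k$ by parking. By Lemma 6.2, its generators bracket the generators of $\mathfrak l_k$ into $\mathfrak l_k$. So $\mathfrak s_k=\mathfrak s_{k-1}\ltimes\mathfrak l_k$, which gives the first equality.

The generators of $\mathfrak s_{k-1}$ commute with $R_k$, so $\mathfrak i_k$ is an ideal of $\mathfrak s_k$. For $a\in R$ and $i<k$, the element $a_i$ commutes with $V'_k$ and with $t_{jk}$ for $j\ne i$. Also

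$$[a_i,t_{ik}]=-[a_k,t_{ik}]\in\mathfrak i_k .$$

Hence $\mathfrak j_{k-1}$ acts trivially on $\mathfrak l_k/\mathfrak i_k$, and $\mathfrak j_k=\mathfrak j_{k-1}\oplus\mathfrak i_k$. This gives the second equality.

The description of $dw$ shows that $\Delta(\mathfrak s_1)\subset\mathfrak s_2$ and $\Delta(\mathfrak j_1)\subset\mathfrak j_2$. The last two claims follow, since $\Delta$ takes values in $\mathfrak f_2$. ∎

### 6.3. The classes attached to a family

Let $\mathrm{Homeo}_*(X)$ be the stabilizer of the image of $x$, and let $\phi\in\pi_n\mathrm{Homeo}_*(X)$. Lift $\phi$ to a based family of homeomorphisms of $M$. The lifted family commutes with $H$ and fixes $Hx$ pointwise. All brackets $[p,q]$ below are the classes of Section 3.2 for this family. A configuration in $Hx$ is its own anchor.

Call $x'\ne x$ *near* if it lies in a small ball about $x$ that every $\phi_b$ maps into $B$. Then $(x,x')$ is anchored by $\{x\}\times(B\setminus x)$. Define

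$$c(h)=[x,hx]\in\mathfrak g_1,\qquad u(h)=[(x,x'),(x,hx)]\in\mathfrak f_2\quad(h\ne1).$$

These classes have degree $n$, and $u(h)$ does not depend on the near point. Additivity and equivariance give $c(kh)=c(k)+k\,c(h)$, so $c$ is a 1-cocycle on $H$.

**Lemma 6.4.** *The element $u(h)-c(h)_2$ takes a single value $v\in\mathfrak f_2$ for all but finitely many $h$. For every $k\in H$,*

$$kv-v=\Delta c(k).\tag{6.2}$$

*Proof.* Fix a finite symmetric generating set of $H$, and a path from $x$ to $sx$ for each generator $s$. Let $K$ be a compact set containing the images of these paths under all $\phi_b$. For all but finitely many $h$ we have $x\in M_{hK}$, and then

$$u(hs)-u(h)=[(x,hx),(x,hsx)]=(h\,c(s))_2=c(hs)_2-c(h)_2 .$$

The first claim follows because $H$ has one end.

Now fix $k$, and take $x'$ close enough to $x$. Join $(x,x')$ to $(kx,kx')$ by a path so close to the diagonal that its images under all $\phi_b$ lie in $U$. The resulting class comes from $U$ and projects to $c(k)$, so it equals $dc(k)$. For all but finitely many $h$, we also have $[(x,hx),(kx,hx)]=c(k)_1$.

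We compare two routes from $(x,x')$ to $(kx,hx)$, one through $(kx,kx')$ and one through $(x,hx)$. This gives

$$dc(k)+k\,u(k^{-1}h)=u(h)+c(k)_1 .$$

Substituting $u(h)=v+c(h)_2$ and $k\,u(k^{-1}h)=kv+c(h)_2-c(k)_2$ gives (6.2). ∎

The classes $c$ and $v$ are additive in $\phi$, so we extend them linearly to $\pi_n^{\mathbb Q}\mathrm{Homeo}_*(X)$.

**Lemma 6.5.** *For every $w\in\mathfrak g_1$ of degree $n$, there is an element of $\pi_n^{\mathbb Q}\mathrm{Homeo}_*(X)$ that vanishes in $\pi_n^{\mathbb Q}\mathrm{Homeo}(X)$ and has $c(h)=hw-w$ and $v=\Delta w$.*

*Proof.* We may assume that $w\in\pi_{n+1}(M)=\pi_{n+1}(X)$. The evaluation fibration $\mathrm{Homeo}(X)\to X$ gives a family $\Phi$ over $D^{n+1}$. Its boundary $\phi$ lies in $\mathrm{Homeo}_*(X)$, and its lift moves $x$ along $w$.

For a configuration $p$ anchored by $A$, let $\langle p\rangle$ be the class of $\Phi(p)$ in $\pi^{\mathbb Q}_{n+1}(C_k(M),A)\cong\pi^{\mathbb Q}_{n+1}C_k(M)$. With a suitable orientation of $D^{n+1}$, we have $[p,q]=\langle q\rangle-\langle p\rangle$.

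Now $\langle hx\rangle=hw$, and $\langle(x,x')\rangle=dw$ when $x'$ is close to $x$. For all but finitely many $h$, the sets swept out by $x$ and by $hx$ are far apart, and $\langle(x,hx)\rangle=w_1+(hw)_2$. Hence $c(h)=hw-w$ and $v=w_1+w_2-dw$. ∎

Next we express $\Psi_X(\phi)$ through $v$. Use the coordinates on $B$, in which $x=0$. Let $x_\pm=\pm\rho\mathbf e$ be near points, and put

$$p_-=(\delta x_-,x,x_+),\qquad p_+=(x_-,x,\delta x_+).$$

Choose a tiny closed round ball $B'$ about $x$ that misses all the points $\phi_b(x_\pm)$. Then choose $\delta$ so small that all the points $\phi_b(\delta x_\pm)$ lie in $B'$. The configuration $p_-$ is anchored by $(B'\setminus x)\times\{x\}\times(B\setminus B')$, and $p_+$ is anchored symmetrically.

Taking a path of near points, we obtain $[p_-,p_+]$ as a class $\psi\in\pi_{n+1}^{\mathbb Q}C_3(B)$. By (4.1) and Definition 4.1, $\Psi_X(\phi)=P^0_*\psi$. In this degree,

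$$\pi^{\mathbb Q}_{n+1}C_3(B)=\pi^{\mathbb Q}_{n+1}(B\setminus\{\text{two points}\}).$$

By (6.1), we may therefore regard $\psi$ as an element of $L(t_{13},t_{23})\subset\mathfrak f_3$.

By (6.1) again, $v$ is a Lie polynomial in $t$ and the elements $w_2$, for $w\in V\oplus\widetilde W$. Let $v\{j;t'\}\in\mathfrak g_3$ be the result of replacing each $w_2$ by $w_j$ and $t$ by $t'$.

**Lemma 6.6.** *In $\mathfrak g_3$,*

$$\psi=v\{3;t_{13}+t_{23}\}-v\{3;t_{23}\}+v\{1;t_{12}\}-v\{1;t_{12}+t_{13}\}.$$

*Proof.* Choose a bi-infinite geodesic $(h_m)_{m\in\mathbb Z}$ in the Cayley graph, with $h_0=1$. Put $y_\pm=h_{\pm m}x$, where $m$ is large. After choosing $m$, fix paths from $x_\pm$ to $y_\pm$ that avoid $x$. Shrink $B'$ and $\delta$ so that the images of these paths under all $\phi_b$ miss $B'$. By additivity,

$$\begin{aligned}\psi={}&[p_-,(\delta x_-,x,y_+)]+[(\delta x_-,x,y_+),(y_-,x,y_+)]\\&-[p_+,(y_-,x,\delta x_+)]-[(y_-,x,\delta x_+),(y_-,x,y_+)].\end{aligned}\tag{6.3}$$

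The first term comes from $(B'\setminus x)\times\{x\}\times(M\setminus B')$. In our degree, only the last factor has rational homotopy. So this term is the image of $u(h_m)=v+c(h_m)_2$ under the map

$$\mathfrak f_2\cong\pi^{\mathbb Q}_{*+1}(M\setminus B')\to\mathfrak g_3 .$$

This map replaces the first point of a pair by two nearby points. It sends $w_2$ to $w_3$ and $t$ to $t_{13}+t_{23}$. So the first term equals $v\{3;t_{13}+t_{23}\}+c(h_m)_3$.

For the last bracket in (6.3), fix $m_0$ so large that $u(h_{m_0})=v+c(h_{m_0})_2$. Take it also large enough that $gx\in M_{hK}$ whenever $g$ and $h$ have word distance at least $m_0$, with $K$ as in Lemma 6.4. Move the third point first to $h_{m_0}x$, and then along the geodesic to $y_+$.

The first stage takes place in a compact set $K'$ that does not depend on $m$ or $\delta$. For large $m$ we have $y_-\in M_{K'}$. So this stage contributes a parked copy of $u(h_{m_0})$, namely $v\{3;t_{23}\}+c(h_{m_0})_3$. Each later step takes place in some $h_jK$ with $j\ge m_0$, and both $x$ and $y_-$ lie in $M_{h_jK}$. Such a step contributes $c(h_{j+1})_3-c(h_j)_3$. So the last bracket equals $v\{3;t_{23}\}+c(h_m)_3$.

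Exchanging the roles of the first and third points computes the other two brackets. The second is $v\{1;t_{12}\}+c(h_{-m})_1$, and the third is $v\{1;t_{12}+t_{13}\}+c(h_{-m})_1$. The terms involving $c$ cancel in (6.3). ∎

### 6.4. Proof of Theorem 1.4(2)

Let $\phi\in\pi_n^{\mathbb Q}\mathrm{Homeo}(X)$. Its evaluation at the base point has trivial Whitehead products with all classes, so it is a central element of $\mathfrak g_1$ of degree $n-1\ge4$. A free graded Lie algebra on at least two generators has trivial centre. If $\mathfrak g_1$ has at most one generator, it vanishes above degree 2. So the evaluation is zero, and we may take $\phi\in\pi_n^{\mathbb Q}\mathrm{Homeo}_*(X)$.

By Lemma 6.5, we may change $c$ by any coboundary without changing $\Psi_X(\phi)$. From now on we work in degree $n$. We use that a free graded Lie algebra over $\mathbb Q$ is naturally a direct summand of the tensor algebra.

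*Step 1: removing $W$.* Filter $\mathfrak g_1$ and $\mathfrak f_2$ by the number of letters from $\widetilde W$. The filtrations are $H$-invariant, because $h\widetilde W\subset\widetilde W+[V,V]$. The bottom terms are $L(V)$ and $L(V_2,t)$. Every other filtration quotient is a direct summand of a module of the form $W\otimes A$. By Lemmas 6.1 and 3.2(1), $H^0$ and $H^1$ vanish on $\mathfrak g_1/L(V)$ and on $\mathfrak f_2/L(V_2,t)$.

We may therefore assume that $c$ takes values in $L(V)$. By (6.2) and Lemma 6.3, applied with $V'=V$, the class of $v$ in $\mathfrak f_2/L(V_2,t)$ is then $H$-invariant. Hence $v\in L(V_2,t)$.

*Step 2: passing to the radical.* Choose a finitely generated submodule $V'\subset V$ such that $c$ takes values in $L(V')=\mathfrak s_1$ and $v\in\mathfrak l_2$. Let $b_1,\dots,b_r$ generate $V'$, and consider

$$V'\to(\mathbb QH)^r,\qquad a\mapsto\Bigl(\sum_{h\in H}\lambda(a,hb_i)\,h\Bigr)_{i=1}^r .$$

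The sums are finite because $H$ acts properly on $M$. This map is $H$-equivariant and has kernel $R$. So $\bar V=V'/R$ embeds in a free module.

The degree $n$ part of $\mathfrak s_1/\mathfrak j_1=L(\bar V)$ is a direct summand of $\bar V^{\otimes n}$. By Lemma 3.2(2), we can subtract from $c$ the coboundary of some $w\in\mathfrak s_1$, so that $c$ takes values in $\mathfrak j_1$. This replaces $v$ by $v-\Delta w$, which still lies in $\mathfrak l_2$.

By (6.2) and Lemma 6.3, the class of $v$ in $\mathfrak l_2/\mathfrak i_2=L(\bar V,t)$ is now $H$-invariant. Since $[t,t]=0$, every nonzero Lie monomial of degree $n$ contains a letter from $\bar V$. So the degree $n$ part of $L(\bar V,t)$ embeds in a module of the form $\bar V\otimes A$. By Lemma 3.2(2), it has no nonzero invariants. Hence $v\in\mathfrak i_2$.

*Step 3: conclusion.* Since $v\in\mathfrak i_2$, each of the four terms in Lemma 6.6 lies in $\mathfrak j_3$. By Lemma 6.3,

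$$\psi\in\mathfrak j_3\cap L(t_{13},t_{23})=\mathfrak i_3\cap L(t_{13},t_{23})=0 .$$

Therefore $\Psi_X(\phi)=P^0_*\psi=0$. ∎

## 7. Applications to exotic bundles

**Proposition 7.1.** *Let $\bar X$ be a compact connected oriented smooth 4-manifold with interior $X$. Suppose that $\bar X$ has nonempty boundary or vanishing signature. For every based loop $f$ in $G$, there are an integer $m\neq0$ and a class $\chi\in\pi_6(\mathrm{Homeo}(X),\mathrm{Diff}(X))$ whose germ is $m\cdot\mathrm{sc}(f)$.*

*Proof.* Choose a metric on $\bar X$ for which $X$ contains a flat ball $B$ of radius 10, and use $B$ as the chart. Write $B_r$ for the concentric ball of radius $r$. Let $p:Z\to\bar X$ be the principal $SO(5)$-bundle of oriented orthonormal frames of $T\bar X\oplus\mathbb R$.

*A loop at every point.* Identify $D^4$ with a hemisphere of $S^4$, and put $Q=\mathrm{Diff}^+(S^4)/SO(5)$. The natural map $j:G\to Q$ is a weak equivalence, by the standard splitting $\mathrm{Diff}^+(S^4)\simeq G\times SO(5)$. The group $SO(5)$ acts on $Q$ by left multiplication and fixes the base point. The map $j$ is $SO(4)$-equivariant, where $SO(4)$ acts on $G$ by conjugation.

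Consider the bundle over $Z$ whose fibre at $z$ is $\mathrm{Diff}_\partial$ of the unit disc in $T_{p(z)}\bar X$. The map $j$ gives a fibrewise pointed weak equivalence from this bundle to the pullback of $Z\times_{SO(5)}Q$, which is $Z\times Q$. Lift the constant family of loops $j\circ f$ through this equivalence, up to homotopy. We obtain a continuous family of based loops $f_z$ of diffeomorphisms of the tangent discs.

Over the flat ball, $Z=B\times SO(5)$. After a homotopy, we may assume that $f_{(x,A)}$ is independent of $x\in B_4$. The loop $f_{(0,1)}$ is homotopic to $f$.

*Sweeping.* Choose a continuous function $r:X\to(0,1]$ that is smaller than the injectivity radius of $X$, equals 1 on $B_4$, and tends to 0 at $\partial\bar X$. Use the exponential map to place $f_z$ in the ball of radius $r(p(z))$ about $p(z)$, and extend it by the identity.

Let $Z^+=Z/\partial Z$, which means $Z$ with a disjoint base point if $\partial Z$ is empty. As $z$ approaches $\partial Z$, the supports leave every compact subset of $X$. So we obtain a continuous map $\Sigma Z^+\to\mathrm{Diff}(X)$. The Alexander trick in each ball extends it to a map of pairs

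$$g:(C\Sigma Z^+,\Sigma Z^+)\to(\mathrm{Homeo}(X),\mathrm{Diff}(X)).$$

*A spherical class.* Consider the rational Serre spectral sequence of $p$, relative to the boundary. The only possible differential on the fundamental class lands in $H_0(\bar X,\partial\bar X;H_3SO(5))$, and it is a nonzero multiple of the cap product with $p_1(\bar X)$. It vanishes by hypothesis. Hence

$$H_4(Z,\partial Z;\mathbb Q)\to H_4(\bar X,\partial\bar X;\mathbb Q)$$

is onto. The rational Hurewicz map of a suspension is onto as well. So there is a map $s:S^5\to\Sigma Z^+$ whose homology class projects to $m[\bar X]$, for some $m\ne0$. Let $\chi=g\circ Cs$.

*The germ.* If $p(z)\notin B_2$, the homeomorphisms attached to $z$ are the identity on $D^4=B_1$. So the restriction of $g$ to $D^4$ factors through the collapse map

$$\Sigma Z^+\to\Sigma\bigl((B_4/\partial B_4)\wedge SO(5)_+\bigr),$$

and it takes values in embeddings into $B$. The target of the collapse map is 4-connected, and its $\pi_5\cong\mathbb Z$ is generated by the bottom cell. So $s$ maps to $\pm m$ times this generator.

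On the bottom cell, the family of embeddings is $y\mapsto F_b(y-x)+x$, where $F$ is the Alexander isotopy of $f_{(0,1)}$. After the substitution $x\mapsto-x$, this is the family that defines $\mathrm{sc}(f)$. So the germ of $\chi$ is $\pm m\cdot\mathrm{sc}(f)$. ∎

*Proof of Theorem 1.2.* The group $\pi_1(X)$ is finitely presented. By the theorems of Stallings and Dunwoody [Du], it is the fundamental group of a finite graph of groups with finite edge groups. The vertex groups are finitely generated, and each is finite or one-ended. If they were all finite, $\pi_1(X)$ would be virtually free. So Theorem 1.4(2) applies to $X$.

By Theorem 3.3, there is a loop $f$ with $I(f)\ne0$. Let $\chi$ be the class given by Proposition 7.1. By Theorem 1.4(1),

$$\Psi_X(\chi)=m\,\Psi(\mathrm{sc}f)\ne0 .$$

By Theorem 1.4(2), no nonzero multiple of $\chi$ comes from $\pi_6\mathrm{Homeo}(X)$. Now use the exact sequence

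$$\pi_6\mathrm{Homeo}(X)\to\pi_6(\mathrm{Homeo}(X),\mathrm{Diff}(X))\xrightarrow{\ \partial\ }\pi_5\mathrm{Diff}(X)\xrightarrow{\ i_*\ }\pi_5\mathrm{Homeo}(X).$$

It shows that $\partial\chi$ has infinite order and lies in the kernel of $i_*$. ∎

*Proof of Corollary 1.3.* By Theorem 1.2, it is enough to show that $\pi_5^{\mathbb Q}(\Gamma)=0$. If this fails, the Lie algebra of $\Gamma$ has a factor $\mathfrak{su}(k)$ with $k\ge3$, and so $SU(3)$ acts nontrivially on $X$. Every proper closed subgroup of $SU(3)$ has codimension at least 4. So there is an orbit of dimension 4, and the action is transitive. This forces $\pi_1(X)$ to be finite, a contradiction. ∎
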